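\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\PP{\mathbb P}\def\HH{\mathbb H}
\def\OO{\mathcal O}\def\DD{\mathcal D}\def\cP{\mathcal P}\def\mm{\mathfrak m}
\def\bg{\mathbf g}\def\bh{\mathbf h}\def\bm{\mathbf m}\def\bv{\mathbf v}
\def\ii{\mathrm i}\def\exc{\le_{\rm exc}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[Sharp exponents for greatest common divisors]{Sharp exponents for greatest common divisors of analytic functions on algebraic tori}
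\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the counting function of a Zariski dense entire curve in $(\CC^*)^n$ along a subscheme of codimension $c\ge2$ is at most $T(r)^{1/c+\epsilon}$, outside a set of finite measure. The exponent $1/c$ is optimal, and the growth of the curve is unrestricted. This replaces the bound $\epsilon T(r)$ in the gcd theorems of Noguchi--Winkelmann--Yamanoi and Levin--Wang for tori. We deduce a second main theorem with truncation level one whose error term has the optimal exponent, and a version with moving targets.
\end{abstract}
\maketitle

\section{Introduction}

We determine, up to an $\epsilon$ in the exponent, how often a Zariski dense entire curve in an algebraic torus can meet a subvariety of given codimension. Let $\bg=(g_1,\dots,g_n):\CC\to(\CC^*)^n$ be holomorphic. Its image is Zariski dense exactly when $\bg^{\bm}=g_1^{m_1}\cdots g_n^{m_n}$ is nonconstant for every nonzero $\bm\in\ZZ^n$. The basic estimate for such curves is the following.

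\begin{theorem}[Noguchi, Winkelmann, Yamanoi \cite{NWY}; Levin, Wang {\cite[Th.~1.2]{LW}}]\label{tLW}
Suppose that $\bg$ has Zariski dense image, and let $Y\subset(\CC^*)^n$ be a closed subscheme of codimension at least $2$. Then $N_{\bg}(Y,r)\exc\epsilon T_{\bg}(r)$ for every $\epsilon>0$.
\end{theorem}

The symbol $\exc$ denotes an inequality valid outside a set of $r$ of finite Lebesgue measure. The remaining notation is recalled in Section~\ref{sBack}. The theorem was proved in \cite{NWY} for semi-abelian varieties. Levin and Wang gave a different proof for tori, together with a bound for the characteristic function of $Y$ on toric compactifications and a version with moving targets. Later work treats truncated second main theorems with moving targets \cite{GSW}, curves highly ramified over the boundary \cite{RW}, and maps from $\CC^p$ \cite{Wa}. For curves of finite order, Yao recently obtained a power saving.

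\begin{theorem}[Yao {\cite[Cor.~1.7]{Yao}}]\label{tYao}
In Theorem~\ref{tLW}, suppose that the $g_j$ are exponentials of polynomials of maximal degree $d$. Then $N_{\bg}(Y,r)=O(r^{\lfloor d/2\rfloor})$ if $d\ge2$, and $N_{\bg}(Y,r)\le(\log r)^{O(1)}$ if $d=1$.
\end{theorem}

Our main result gives the optimal power saving for all entire curves and in every codimension.

\begin{theorem}\label{main}
Let $\bg:\CC\to(\CC^*)^n$ be a holomorphic map with Zariski dense image. Let $Y\subset(\CC^*)^n$ be a closed subscheme of codimension at least $c$, where $c\ge2$ is an integer. Let $\epsilon>0$.
\begin{enumerate}
\item We have
$$N_{\bg}(Y,r)\exc T_{\bg}(r)^{1/c+\epsilon}.$$
\item Let $X$ be a nonsingular projective toric compactification of $(\CC^*)^n$, and suppose that the closure $\overline Y$ contains no torus-fixed point of $X$. Then
$$T_{\overline Y,\bg}(r)\exc T_{\bg}(r)^{1/c+\epsilon}.$$
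\end{enumerate}
\end{theorem}

The hypothesis in (b) is the general position condition of \cite[Th.~1.2]{LW}.

\begin{remark}\label{sharp}
The exponent $1/c$ is optimal for all $n\ge c\ge2$, in finite and in infinite order. Let $\phi(z)=z$ or $\phi(z)=e^z$. Put $g_j=e^{2\pi\ii\phi^j}$ for $j\le c$, and $g_j=e^{\alpha_jz}$ for $j>c$, where the $\alpha_j$ are real and linearly independent over $\QQ$. The curve meets $Y=\{x_1=\dots=x_c=1\}$ whenever $\phi(z)\in\ZZ$. In the first case $N_{\bg}(Y,r)\gg r$ and $T_{\bg}(r)\ll r^c$. In the second, $N_{\bg}(Y,r)\gg e^r/r$ and $T_{\bg}(r)\ll e^{cr}$.
\end{remark}

In terms of greatest common divisors, we obtain the following improvements of \cite[Th.~1.3, Cor.~1.4]{LW}.

\begin{theorem}\label{gcd}
Let $F,G\in\CC[x_1,\dots,x_n]$ be nonconstant and coprime, let $\bg:\CC\to(\CC^*)^n$ be holomorphic with Zariski dense image, and let $\epsilon>0$.
\begin{enumerate}
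\item We have $N_{\gcd}(F(\bg),G(\bg),r)\exc\max_jT_{g_j}(r)^{1/2+\epsilon}$.
\item If $F(0)\ne0$ or $G(0)\ne0$, the same bound holds for $T_{\gcd}(F(\bg),G(\bg),r)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{fg}
If $f$ and $g$ are nonconstant, zero-free, multiplicatively independent entire functions, then for every $\epsilon>0$,
$$N_{\gcd}(f-1,g-1,r)\exc\max\{T_f(r),T_g(r)\}^{1/2+\epsilon}.$$
\end{corollary}

The second main theorem with truncation level one in \cite{NWY} has error term $\epsilon T_{\bg}(r)$. For tori we reduce this as well.

\begin{theorem}\label{smt}
Let $\bg$ and $X$ be as in Theorem~\ref{main}, let $D$ be a reduced effective divisor on $X$, and let $\epsilon>0$.
\begin{enumerate}
\item We have $N_{\bg}(D,r)-N^{(1)}_{\bg}(D,r)\exc T_{\bg}(r)^{1/2+\epsilon}$.
\item If $D$ contains no torus-fixed point, then
$$T_{D,\bg}(r)\exc N^{(1)}_{\bg}(D,r)+T_{\bg}(r)^{1/2+\epsilon}.$$
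\end{enumerate}
\end{theorem}

Another application concerns the quotient problem. For a polynomial $G$, let $\mathfrak g_G$ be the projective curve whose coordinates are the monomials of $G$ evaluated at $\bg$. The next statement is proved in \cite[Cor.~1.8]{LW} under the stronger assumption $T_{\mathfrak g_G}\asymp T_{\bg}$.

\begin{corollary}\label{quot}
Let $F,G\in\CC[x_1,\dots,x_n]$ be nonconstant and coprime, with $G(0)\ne0$. Let $\bg:\CC\to(\CC^*)^n$ be holomorphic, and suppose that for some $\epsilon>0$ we have $T_{\mathfrak g_G}(r)\ge T_{\bg}(r)^{1/2+\epsilon}$ on a set of infinite measure. If $F(\bg)/G(\bg)$ is entire, then $\bg^{\bm}$ is constant for some $\bm\ne0$.
\end{corollary}

The curve $(e^{2\pi\ii z},e^{2\pi\ii z^2})$ shows that $1/2$ cannot be lowered in the last two statements. Take $D=\{(x_1-1)(x_2-1)=0\}\subset\PP^1\times\PP^1$ for the first, and $F=x_2-1$, $G=x_1-1$ for the second. Moving targets are discussed in Section~\ref{sMoving}.

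\begin{remark}
For curves of finite order and $c=2$, Theorem~\ref{tYao} is more precise than Theorem~\ref{main}(a), as it has neither an $\epsilon$ nor an exceptional set. In finite order, the exponent $1/n$ for the preimage of a point appears in \cite[Prop.~3.5]{Yao}. We do not know whether $\epsilon$ can be removed in general. We do not treat semi-abelian varieties, or the asymptotic estimate \cite[Th.~1.5]{LW} for functions with zeros and poles.
\end{remark}

We briefly describe the method and its antecedents. Over function fields, Corvaja and Zannier \cite{CZ} used Wronskians to prove a gcd bound with exponent $2/3$. We follow instead the strategy of Pila and Zannier \cite{PZ}. Write $\bg=e^{\bh}$. A point of $\bg^{-1}(Y)$ gives an integer vector $\bv=(\bh-\operatorname{Log}\bg)/2\pi\ii$, and one combines the determinant method \cite{BP,PW} for these vectors with Ax's theorem \cite{Ax}. Theorem~\ref{tYao} is proved in this way; according to \cite{Yao}, Binyamini independently noted the case of exponential sums. Dolce and Zucconi \cite{DZ} apply point counting to gcd problems on abelian varieties over function fields.

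When $\bh$ is transcendental, its graph is not definable in any o-minimal structure, and the counting theorems do not apply directly. One can approximate $\bh$ by polynomials, but this loses essential information. For example, if $\lambda$ is an extreme Liouville number, the curve $(e^{\phi},e^{\lambda\phi})$ has far more near-intersections with $(1,1)$ than Theorem~\ref{main} would allow. We therefore work in a valued ultrapower. Approximate counting produces derivations of its residue field (Proposition~\ref{residue}). We lift these to derivations satisfying the differential equations of $\bh$ and of the exponential function exactly (Proposition~\ref{lift}), and Ax's argument then applies.

Section~\ref{sBack} collects the tools. The key theorem is proved in Section~\ref{sKey}, and the results above are deduced from it in Section~\ref{sMain}.

\section{Background material}\label{sBack}

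\subsection{Nevanlinna theory}
Our notation is that of \cite[\S2]{LW}. In particular, $T(r)=T_{\bg}(r)$ is the characteristic function of $[1:g_1:\dots:g_n]$, so that $\max_jT_{g_j}\le T\le\sum_jT_{g_j}$. We write $N_{\gcd}(f_1,\dots,f_q,r)$ for the counting function of the common zeros of $f_1,\dots,f_q$, each taken with its least multiplicity. If $F_1,\dots,F_q$ generate the ideal of $Y$, then $N_{\bg}(Y,r)=N_{\gcd}(F_1(\bg),\dots,F_q(\bg),r)$. The function $T_{\gcd}(f,g,r)=T_{[1:f:g]}(r)-T_{[f:g]}(r)$ satisfies
\begin{equation}\label{Tgcd}
T_{\gcd}(f,g,r)\le N_{\gcd}(f,g,r)+m_g(0,r)+O(1)
\end{equation}
by \cite[Lemma 2.10]{LW}.

We use the Poisson--Jensen formula and the logarithmic derivative lemma \cite{Hay}, the latter in the form
\begin{equation}\label{lld}
m_{f'/f}(\infty,r)\ll_f1+\log^+T_f(\rho)+\log\rho+\log^+\frac1{\rho-r}\qquad(1\le r<\rho).
\end{equation}
We also use Borel's growth lemma: a continuous nondecreasing function $U\ge1$ satisfies
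\begin{equation}\label{borel}
U(r+U(r)^{-2})\exc U(r)+1.
\end{equation}

Let $\bg$ be nonconstant, and write $g_j=e^{h_j}$ with $h_j$ entire. The Schwarz integral formula gives, for large $r<\rho$,
\begin{equation}\label{hbound}
\max_{|z|\le r}|h_j(z)|\ll\frac{\rho}{\rho-r}\,T(\rho).
\end{equation}
If the $h_j$ are polynomials of maximal degree $d$, then $T(r)\asymp r^d$. Otherwise \eqref{hbound} shows that $r=T(r)^{o(1)}$. In both cases $r\ll T(r)$.

\begin{definition}
A meromorphic function $a$ is \emph{very small} with respect to $\bg$ if $T_a(r)\exc T_{\bg}(r)^\epsilon$ for every $\epsilon>0$. These functions form a field $K^\circ_{\bg}$.
\end{definition}

By \eqref{lld}--\eqref{hbound}, this field is closed under differentiation and contains $z,h_1,\dots,h_n$.

\begin{lemma}\label{monomials}
Let $K$ be a differential field of meromorphic functions containing $\CC$ and $h_1',\dots,h_n'$.
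\begin{enumerate}
\item If $\bg^{\bm}\notin K$ for all $\bm\ne0$, then the $\bg^{\bm}$ are linearly independent over $K$.
\item Let $f=\sum_{j=1}^kb_j\bg^{\bm_j}$, where $b_j\in K$ and the summands are linearly independent over $\CC$. Then each $\bg^{\bm_j}$ is a $K$-linear combination of $f,f',\dots,f^{(k-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), divide a shortest relation by one of its terms and differentiate; the result is a shorter nontrivial relation. For (b), write $f^{(i)}=\sum_jb_{ij}\bg^{\bm_j}$ with $b_{ij}\in K$. The matrix $(b_{ij})$ is invertible because the Wronskian of the summands is nonzero.
\end{proof}

\subsection{Semialgebraic sets and integer points}
A \emph{hypersurface} of degree at most $d$ in $\RR^k$ is the zero set of a nonzero real polynomial of degree at most $d$. The first lemma is a variant of Yomdin's quantitative Sard theorem \cite{Yo}.

\begin{lemma}\label{sard}
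Fix positive integers $k\le N$ and $N'$. There is a constant $b$ with the following property. Let $d\ge2$, let $P:\RR^N\to\RR^{N'}$ be a polynomial map of degree at most $d$, and let $B,\delta,\rho>0$. Then there is a hypersurface $Z\subset\RR^k$ of degree at most $d^b$ such that, whenever
$$|a|\le B,\qquad|P(a)|\le\delta,\qquad\operatorname{dist}((a_1,\dots,a_k),Z)>\rho,$$
some $\tau\in\RR^N$ satisfies
$$(\tau_1,\dots,\tau_k)=(1,0,\dots,0),\qquad|\tau|\le d^bB/\rho,\qquad|dP(a)\tau|\le d^b\delta/\rho.$$
\end{lemma}

\begin{proof}
For $M>0$, let $W$ be the set of $a$ with $|a|\le B$ and $|P(a)|\le\delta$ for which no $\tau$ with the prescribed first $k$ coordinates satisfies $|\tau|\le MB$ and $|dP(a)\tau|\le M\delta$. Let $W'\subset\RR^k$ be its projection. Define a section $\sigma:W'\to W$ one coordinate at a time, always taking the midpoint of the leftmost component of the set of available values. These objects are defined by first-order formulas of fixed shape. By effective quantifier elimination \cite[Ch.~14]{BPR}, they are described by $d^{O(1)}$ polynomials of degree $d^{O(1)}$, uniformly in $B,\delta,M$. The same holds for $P\circ\sigma$.

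Suppose that $W'$ contains a segment of length $\rho$ parallel to the first axis. Along it, each coordinate of $\sigma/B$ and of $(P\circ\sigma)/\delta$ is bounded by $1$, and is piecewise monotone and $C^1$ with $d^{O(1)}$ pieces. The sum of the absolute values of their derivatives therefore has integral $d^{O(1)}$. At some point this sum is at most $d^b/\rho$, if $b$ is large enough. For $M=d^b/\rho$, this contradicts the definition of $W$.

With this $M$, every point of $W'$ is thus within $\rho$ of the boundary of $W'$. Let $Z$ be defined by the product of the nonzero polynomials describing $W'$.
\end{proof}

The next lemma is the determinant method of Bombieri and Pila \cite{BP}. Its use for points near a set, rather than on it, follows Habegger \cite{Hab}.

\begin{lemma}\label{det}
Given $k\ge1$ and $\eta>0$, there are constants $b,d_0,B_0$ with the following property. Let $d\ge2$, let $Z\subset\RR^k$ be a hypersurface of degree at most $d$, and let $B\ge B_0$ be an integer. Then the points of $\ZZ^k\cap[-B,B]^k$ within $B^{-b}$ of $Z$ lie on at most $d^bB^\eta$ hypersurfaces of degree at most $d_0$.
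\end{lemma}

\begin{proof}
The case $k=1$ is trivial. Let $k\ge2$, put $\mu=\binom{d_0+k}{k}$, and rescale by $1/(2B)$. By \cite[Th.~1]{BN}, the part of the rescaled hypersurface in $[-1,1]^k$ is covered by the images of $d^{O(1)}$ maps on $(0,1)^{k-1}$ with bounded $C^\mu$ norm. Here the constants depend only on $k$ and $\mu$. Divide each domain into cubes of side $\rho\asymp B^{-\eta/k}$.

Take $\mu$ rescaled integer points within $B^{-b}$ of the image of one cube, and form the determinant of the monomials of degree at most $d_0$ at these points. Taylor expansion bounds it by $O(\rho^\beta+B^{-b})$, where $\beta$ is the sum of the $\mu$ smallest degrees of monomials in $k-1$ variables. We have $\beta\gg_k\mu d_0^{k/(k-1)}$, while a nonzero determinant has absolute value at least $(2B)^{-d_0\mu}$. Choosing $d_0$, and then $b$ and $B_0$, sufficiently large makes all such determinants vanish. The points belonging to one cube then lie on one hypersurface of degree at most $d_0$.
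\end{proof}

\begin{theorem}[Bombieri, Pila \cite{BP}; Pila \cite{Pi}]\label{pila}
An absolutely irreducible real algebraic curve of degree $d$ in affine $k$-space contains $O_{k,d,\eta}(B^{1/d+\eta})$ points of $\ZZ^k\cap[-B,B]^k$, for $B\ge1$ and $\eta>0$.
\end{theorem}

\subsection{Derivations and differentials}
We need the following form of the argument in \cite{Ax}.

\begin{lemma}\label{ax}
Let $E_1\subset E$ be fields of characteristic zero, with $E_1$ algebraically closed. Let $\nabla$ be a derivation of $E_1$, and let $z\in E_1$ satisfy $\nabla z=1$. Let $\DD$ be an $E$-vector space of derivations of $E$ with common kernel $k\subset E_1$. Let $\xi\in(E^*)^n$ and $y\in E^n$, and suppose that every $\partial\in\DD$ satisfies
$$\partial f=(\nabla f)\,\partial z\quad(f\in E_1),\qquad\partial\xi_j=\xi_j\,\partial y_j\quad(1\le j\le n).$$
Then the space of $\mathbf a\in E^n$ such that $\sum_ja_j(d\xi_j/\xi_j-dy_j)=0$ in $\Omega_{E/E_1}$ is spanned by vectors in $k^n$. For each such vector $\mathbf a\in k^n$, we have $\mathbf a\cdot y\in E_1$ and
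$$\mathbf a=\sum_l\gamma_l\bm_l\quad\text{with}\quad\gamma_l\in k,\quad\bm_l\in\ZZ^n,\quad\xi^{\bm_l}\in E_1.$$
\end{lemma}

\begin{proof}
The space $\DD$ is spanned by derivations with $\partial z\in\{0,1\}$. These preserve $E_1$, so they act on $\Omega_{E/E_1}$ by $a\,db\mapsto(\partial a)\,db+a\,d(\partial b)$. This action kills each $d\xi_j/\xi_j-dy_j$. Hence the space of relations is stable under coordinatewise application of $\partial$, and its reduced echelon basis has entries in $k$.

Given a relation $\mathbf a\in k^n$, let the $\gamma_l$ be a basis of the group generated by its entries, and write $\mathbf a=\sum\gamma_l\bm_l$. Then $\sum\gamma_l\,d\xi^{\bm_l}/\xi^{\bm_l}=d(\mathbf a\cdot y)$. Since the $\gamma_l\in E_1$ are linearly independent over $\QQ$, such an identity forces the $\xi^{\bm_l}$ and $\mathbf a\cdot y$ to be algebraic over $E_1$ \cite[Prop.~4]{Ro}.
\end{proof}

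\subsection{Hahn series}
Let $T_{\rm an}$ be the theory of the real field with restricted analytic functions. It is model complete, o-minimal and polynomially bounded (see \cite{DMM}). We use two known facts.

First, a submodel that is maximal among those contained in a convex subring maps isomorphically onto the residue field \cite[Th.~2.12]{DL}. Second, if $k$ is a model and $\Gamma$ is a divisible ordered abelian group, then Taylor expansion makes the field $k((t^\Gamma))$ of series with well-ordered support a model. This is in \cite{DMM} for $k=\RR$; see \cite[Ex.~3.6]{Ka} for the general case. The following lemma adapts the embedding argument of \cite[\S3]{DMM}.

\begin{lemma}\label{hahn}
Let $M_0\subset M$ be models of $T_{\rm an}$, and let $\OO$ be a convex subring of $M$ which is the convex hull of $\OO\cap M_0$. Let $k_0\subset k$ be the residue fields and $\Gamma_0\subset\Gamma$ the value groups. There is a field embedding $M\to k((t^\Gamma))$ which preserves valuations and residues, maps $M_0$ into $k_0((t^{\Gamma_0}))$, and commutes with evaluation of convergent real power series at elements of positive valuation.
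\end{lemma}

\begin{proof}
Regard $k_0\subset M_0$ and $k\subset M$ as submodels, with $k_0\subset k$. Consider pairs $(E,j)$, where $E\supset k_0$ is a submodel with residue field $k_E=E\cap k$ and value group $\Gamma_E$, and $j:E\to k_E((t^{\Gamma_E}))$ is an embedding of models that fixes $k_E$ and preserves valuations. In three cases we attach to $u\in M\setminus E$ a series $u'$ whose cut over $j(E)$ corresponds to that of $u$ over $E$.

(i) If $u\in k$, take $u'=u$.

(ii) If $u>0$ and $\val u\notin\Gamma_E$, take $u'=t^{\val u}$.

(iii) If $E(u)$ has the same residue field and value group as $E$, then $\val(u-a)$, $a\in E$, has no maximum. The nested balls $\{x:\val(x-j(a))\ge\val(u-a)\}$ have a common point $u'$ in the spherically complete field $k_E((t^{\Gamma_E}))$. Given $a\in E$, choose $a_1\in E$ with $\val(u-a_1)>\val(u-a)$. Then $u-a$ and $u'-j(a)$ both have the sign of $a_1-a$.

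By o-minimality, $u\mapsto u'$ extends $j$ to the model $E\langle u\rangle$ generated by $u$. Its image lies in $k'((t^{\Gamma'}))$, where $(k',\Gamma')$ is respectively
$$(k_E\langle u\rangle,\Gamma_E),\qquad(k_E,\Gamma_E+\QQ\val u),\qquad(k_E,\Gamma_E).$$
The extension respects the valuation rings, since both are convex hulls of $k_0$. It therefore embeds the residue field of $E\langle u\rangle$ in $k'$ and the value group in $\Gamma'$. These embeddings are the identity on $k'$ and $\Gamma'$, so they are identity maps. We have obtained a larger pair.

Start with $E=k_0$ and take unions at limit stages. First exhaust $M_0$ using (ii) and then (iii). Then exhaust $M$ using (i), (ii) and (iii), in this order.
\end{proof}

\section{Key Theorem}\label{sKey}

All our results come from the following statement. Moving coefficients are needed even for Theorem~\ref{main}, because some of the $g_j$ may be very small.

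\begin{theorem}\label{key}
Let $\bg:\CC\to(\CC^*)^n$ be a nonconstant holomorphic map with $\bg^{\bm}\notin K^\circ_{\bg}$ for all $\bm\ne0$. Let $c\ge2$ be an integer. Let $F_1,\dots,F_q\in K^\circ_{\bg}[x_1^{\pm1},\dots,x_n^{\pm1}]$ define a subscheme of the torus over $K^\circ_{\bg}$ which is empty or has codimension at least $c$. Then for every $\epsilon>0$,
$$N_{\gcd}(F_1(\bg),\dots,F_q(\bg),r)\exc T_{\bg}(r)^{1/c+\epsilon}.$$
\end{theorem}

The proof occupies this section. Suppose that, for some $\epsilon>0$, the inequality fails on a set of infinite measure. Let $K\subset K^\circ_{\bg}$ be the differential field generated over $\CC$ by $z$, the $h_j$, and the coefficients of the $F_j$.

\subsection{Separated sets of common zeros}
Let $U(r)$ be the sum of $1+\log^+T(r)$ and the characteristic functions of these finitely many generators. There are radii $r=r_\nu\to\infty$ at which the inequality fails, and numbers $\ell=\ell_\nu$, such that with
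$$H=H_\nu=T(r_\nu),\qquad\rho_j=r(1+j/\ell),\qquad\Delta_j=\{|z|\le\rho_j\},$$
we have
\begin{equation}\label{scales}
\log H\le\ell=H^{o(1)},\qquad T(\rho_6)\ll H,\qquad U(\rho_6)\le\ell.
\end{equation}
Indeed, if some $h_j$ is transcendental, choose $r_\nu$ so that \eqref{borel} holds and $U(r_\nu)\le H^{1/\nu}$, and put $\ell=6rU(r)^2$. Otherwise $T(2r)\ll T(r)$, so monotonicity gives $U(r)=T(r)^{o(1)}$ without an exceptional set, and we put $\ell=6U(2r)$.

We usually omit $\nu$ and assume it large. The notations $\ell^{O(1)}$ and $H^{o(1)}$ stand for bounds that depend on $\nu$ and on the fixed objects under discussion, but not on the points or cells considered below. By \eqref{hbound} and Cauchy's estimate,
\begin{equation}\label{hsize}
|h_j|,\ |h_j'|\le H^{1+o(1)}\quad\text{on }\Delta_3.
\end{equation}

\begin{lemma}\label{minmod}
Let $f_1,\dots,f_k\in K$ be linearly independent over $\CC$. The following holds uniformly for $f=\sum\gamma_jf_j$ with $\gamma_j\in\CC$ and $\max|\gamma_j|=1$. The function $f$ has at most $\ell^{O(1)}$ zeros and poles in $\Delta_4$, with multiplicity, and $|\log|f||\le\ell^{O(1)}$ at the points of $\Delta_3$ at distance at least $H^{-4}$ from them.
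\end{lemma}

\begin{proof}
Applying \eqref{lld} along finitely many equally spaced radii between $\rho_5$ and $\rho_6$ gives $T_{f_j}(\rho_5)\le\ell^{O(1)}$. Fix a finite set, containing no pole of any $f_j$, on which the $f_j$ are linearly independent. At one of its points $p$ we have $|f(p)|\gg1$.

Apply the Poisson--Jensen formula at $p$ on $\Delta_5$ and on $\Delta_4$. The Green function of $\Delta_5$ with pole $p$ is $\gg1/\ell$ on $\Delta_4$. We obtain the bound $\ell^{O(1)}$ both for the number of zeros and poles in $\Delta_4$ and for the mean of $|\log|f||$ on $\partial\Delta_4$. Now apply the formula on $\Delta_4$ at a point as in the statement. The Poisson kernel and each Green function that occurs are $O(\ell)$.
\end{proof}

Let $\Sigma$ be a set of $\ell^{O(1)}$ points. The points of $\Delta_0$ at distance at least $H^{-3}$ from $\Sigma$ can be covered by $\ell^{O(1)}$ discs of radius at least $H^{-4}$, whose concentric doubles lie in $\Delta_1$ at distance at least $H^{-4}$ from $\Sigma$. To see this, use dyadic squares whose side is a small multiple of $\min\{r/\ell,\operatorname{dist}(\cdot,\Sigma)\}$. There are $O(\ell^2)$ of the largest size, and $O(\#\Sigma)$ of each of $O(\log H)$ smaller sizes. We call this a \emph{Whitney covering} for $\Sigma$.

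\begin{lemma}\label{separated}
There is a set $S_\nu\subset\Delta_0$ of common zeros of the $F_j(\bg)$, at mutual distances at least $H^{-2}$, with $\#S_\nu\ge H^{1/c+\epsilon/2}$.
\end{lemma}

\begin{proof}
We may assume that $F_1\ne0$. Write $f=F_1(\bg)=\sum_{j=1}^kb_j\bg^{\bm_j}$ with $b_j\in K^*$ and distinct $\bm_j$. By Lemma~\ref{monomials}, each $\bg^{\bm_j}$ is a $K$-linear combination of $f,\dots,f^{(k-1)}$. Let $\Sigma$ consist of the zeros and poles in $\Delta_4$ of the $b_j$ and of the nonzero coefficients in these combinations.

Given $z_0\in\Delta_0$, choose $z_1$ within $H^{-2}$ of $z_0$, and a circle about $z_0$ of radius between $4H^{-2}$ and $5H^{-2}$, both at distance at least $2H^{-3}$ from $\Sigma$. By \eqref{hsize}, each $|\bg^{\bm_j}|$ varies by a bounded factor inside the circle. Put $M=\max_j|\bg^{\bm_j}(z_0)|$. Lemma~\ref{minmod} gives $|f|\le Me^{\ell^{O(1)}}$ on the circle, and $\max_{i<k}|f^{(i)}(z_1)|\ge Me^{-\ell^{O(1)}}$. By Cauchy's estimate, $|f(z_2)|\ge Me^{-\ell^{O(1)}}$ for some $z_2$ within $H^{-3}$ of $z_1$.

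The Poisson--Jensen formula at $z_2$ now shows that $f$ has at most $\ell^{O(1)}$ zeros in $|z-z_0|\le H^{-2}$, with multiplicity. The number of common zeros in $\Delta_0$, with multiplicity, is $\gg H^{1/c+\epsilon}/\log r$. A maximal $H^{-2}$-separated set of them therefore has the required size.
\end{proof}

\subsection{A valued field and its constants}\label{ssField}
Let $I$ be the disjoint union of the $S_\nu$, and write $z(\iota)$ for the complex number underlying $\iota\in I$. Call $E\subset I$ \emph{negligible} if $\#(E\cap S_\nu)=o(\#S_\nu)$. Fix an ultrafilter on $I$ containing the complements of all negligible sets. ``Almost everywhere'' means on a member of this ultrafilter.

Let $L_\RR\subset L$ be the corresponding ultrapowers of $\RR\subset\CC$. Thus $L$ consists of the functions $I\to\CC$ modulo equality almost everywhere, and $z,H,\ell\in L$. Define the valuation ring
$$\OO=\{a\in L:|a|\le e^{\ell^A}\text{ for some positive integer }A\}.$$
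Its maximal ideal $\mm$ consists of the $a$ with $|a|\le e^{-\ell^A}$ for every $A$. We write $\val:L^*\to\Gamma$ for the valuation, and use bars for residues and residue fields.

Let $\cP$ be a partition of each $S_\nu$ into subsets, called \emph{cells}. For $\alpha\ge0$, we say that $\cP$ has \emph{level} $\alpha$ if, for some $\eta>0$ and all large $\nu$, the number of cells in $S_\nu$ is at most $H^{-\alpha-\eta}\#S_\nu$. The trivial partition has level $1/c$, and level $\alpha$ implies level $0$. This bookkeeping is modelled on coarse pseudofinite dimension \cite{Hr}.

For $\cP$ of level $0$, let $C=C(\cP)\subset L$ consist of the classes of functions taking at most $H^{o(1)}$ values on each cell. It is enough that this hold on a member of the ultrafilter, since the function can be redefined elsewhere. The set $C$ is closed under arbitrary maps $\CC^k\to\CC$. Hence it is an algebraically closed field, and $C_\RR=C\cap L_\RR$ is an elementary submodel of $L_\RR$ for $T_{\rm an}$. It contains $H$ and $\ell$, and it grows when $\cP$ is refined.

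\begin{lemma}\label{generic}
Evaluation at $z$ embeds $K$ in $\OO$. The fields $\bar K$ and $\bar C$ are linearly disjoint over $\CC$. In particular, $\bar z\notin\bar C$.
\end{lemma}

\begin{proof}
The sets $S_\nu$ are $H^{-2}$-separated and $\cP$ has level $0$. Consequently:
\begin{equation}\label{avoid}
\parbox{0.8\textwidth}{if a set of $H^{o(1)}$ complex numbers is assigned to each cell, then $z$ is almost everywhere at distance at least $H^{-3}$ from that set.}
\end{equation}
Let $f_j\in K$ be linearly independent over $\CC$, and let $\gamma_j\in C\cap\OO$, not all in $\mm$. After dividing by the unit $\max|\gamma_j|$, we may apply Lemma~\ref{minmod} to the $H^{o(1)}$ functions $\sum\gamma_j(\iota)f_j$ that occur on a cell. By \eqref{avoid}, $\sum\gamma_jf_j(z)$ is a unit of $\OO$. All the assertions follow.
\end{proof}

We identify $K$ with its image. Let $\kappa\supset\CC$ be a maximal subfield of $C\cap\OO$. It maps isomorphically onto $\bar C$, because $C$ is algebraically closed. By Lemma~\ref{generic}, $K$ and $\kappa$ are linearly disjoint over $\CC$, and the algebraic closure $K^\sharp$ of $K\kappa$ in $L$ is a subfield of $\OO$.

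We shall twice use the following \emph{specialization}. Let $k\subset L$ be a field containing $\CC$ and linearly disjoint from $K$ over $\CC$. The derivation $d/dz$ of $K$ extends uniquely to a derivation $\nabla$ of the algebraic closure of $Kk$ that vanishes on $k$. By the primitive element theorem, any finite subset of this closure lies in a subring
\begin{equation}\label{ring}
R=(K\otimes_\CC R_0)[1/Q][\vartheta]\simeq(K\otimes_\CC R_0)[1/Q][X]/(\Pi).
\end{equation}
Here $R_0\subset k$ is a finitely generated $\CC$-algebra, which may be taken to contain any prescribed finite subset of $k$; the element $Q\in K\otimes R_0$ is nonzero; and $\Pi$ is monic with invertible discriminant. The ring $R$ is stable under $\nabla$.

Since $R_0$ is finitely presented, evaluating representatives of its generators at almost any $\iota$ gives a homomorphism $\varphi_\iota:R_0\to\CC$ with $\varphi_\iota(Q)\ne0$ in $K$. Each root of $\varphi_\iota(\Pi)$ then defines a $K$-homomorphism from $R$ to an algebraic extension of $K$. It commutes with the derivations, because the root is simple.

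\begin{lemma}\label{constants}
Let $b\in K^\sharp$, and let finitely many $a_l\in(K^\sharp)^*$ and $\gamma_l\in\kappa$ satisfy $\nabla b=\sum\gamma_l\nabla a_l/a_l$. Let $\lambda_l\in L$ satisfy $e^{\lambda_l}=a_l$ and $\operatorname{Im}\lambda_l=O(1)$. Then $b-\sum\gamma_l\lambda_l\in C$.
\end{lemma}

\begin{proof}
Take \eqref{ring} with $k=\kappa$, $\gamma_l\in R_0$ and $b,a_l^{\pm1}\in R$. List the coefficients of $\Pi$, the inverse of its discriminant, and the coefficients of $b$ and $a_l^{\pm1}$ as polynomials in $\vartheta$. This list involves $1/Q$ and finitely many nonzero elements of $K$ and of $R_0$. Those in $R_0$ are units of $\OO$, so we may restrict to $\iota$ at which their absolute values lie between $e^{-\ell^{O(1)}}$ and $e^{\ell^{O(1)}}$.

On a cell, $\varphi_\iota$ takes $H^{o(1)}$ values. For each value $\varphi$, take a Whitney covering for the zeros and poles in $\Delta_4$ of $\varphi(Q)$ and of the elements of $K$ just mentioned. By \eqref{avoid}, $z(\iota)$ almost everywhere lies in one of its discs. By Lemma~\ref{minmod}, the specialized members of the list are holomorphic and bounded by $e^{\ell^{O(1)}}$ on the doubled disc. So the roots of $\varphi(\Pi)$ are holomorphic there and obey a bound of the same form. Almost everywhere, one of them takes the value $\vartheta(\iota)$ at $z(\iota)$.

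This root gives holomorphic functions $\tilde b,\tilde a_l$, with values $b(\iota),a_l(\iota)$ at $z(\iota)$, and $|\log|\tilde a_l||\le\ell^{O(1)}$ on the doubled disc. Let $\log\tilde a_l$ be the branch that is principal at the centre. By the Borel--Carath\'eodory inequality, it is bounded by $\ell^{O(1)}$ on the disc itself. Thus
$$\lambda_l(\iota)=\log\tilde a_l(z(\iota))+2\pi\ii n_l,\qquad n_l\in\ZZ,\quad|n_l|\le\ell^{O(1)}.$$
By hypothesis, $\tilde b-\sum\varphi(\gamma_l)\log\tilde a_l$ is constant. The value of $b-\sum\gamma_l\lambda_l$ at $\iota$ is therefore determined by $\varphi$, the disc, the root and the $n_l$. This leaves $H^{o(1)}$ possibilities on each cell.
\end{proof}

\subsection{Derivations of the residue field}
Define elements of $L$ by
$$\xi_j=g_j(z),\qquad y_j=h_j(z)-2\pi\ii v_j,$$
where $v_j$ is an integer nearest to $\operatorname{Im}h_j(z)/2\pi$. Then $\xi_j=e^{y_j}$, $\operatorname{Im}y_j=O(1)$, and $|y_j|,|v_j|\le H^{1+o(1)}$.

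\emph{From now on, $\cP$ is a partition of level $1/c$ for which $\trdeg_CC(\bv)$ is least.} Put $\Gamma_0=\val C^*$, a divisible group. After an automorphism of the torus, acting on $\bh,y,\bv$ by a matrix in $\mathrm{GL}_n(\ZZ)$, we may assume that $\val\xi_j\in\Gamma_0$ for $j\le p$, while $\val\xi_{p+1},\dots,\val\xi_n$ are linearly independent over $\QQ$ modulo $\Gamma_0$. For $j\le p$, choose $s_j\in C_\RR$ such that
$$\zeta_j=\xi_je^{-s_j}=e^{u_j},\qquad u_j=y_j-s_j,$$
is a unit of $\OO$. Then $|u_j|\le\ell^{O(1)}$.

Let $\bar\DD=\bar\DD(\cP)$ be the space of derivations $\partial$ of $\bar L$ over $\bar C$ such that
\begin{equation}\label{reseq}
\partial\bar f=\overline{f'}\,\partial\bar z\quad(f\in K),\qquad\partial\bar\zeta_j=\bar\zeta_j\,\partial\bar u_j\quad(j\le p).
\end{equation}
We say that $w_1,\dots,w_k$ are \emph{free} for a vector space of derivations if $\partial\mapsto(\partial w_1,\dots,\partial w_k)$ is surjective. We call $w\in(\OO\cap L_\RR)^k$ \emph{thin} if, for every $A$, one can assign to each cell a hypersurface in $\RR^k$ of degree $H^{o(1)}$ so that $w$ is almost everywhere within $e^{-\ell^A}$ of it.

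\begin{proposition}\label{residue}
If $w\in(\OO\cap L_\RR)^k$ is not thin, then there are $\partial_1,\dots,\partial_k\in\bar\DD$, commuting with complex conjugation, such that $(\partial_i\bar w_j)$ is the identity matrix. The same holds with $\cP$ replaced by any refinement of level $0$, keeping $p$, $\zeta_j$ and $u_j$ unchanged.
\end{proposition}

\begin{proof}
Suppose that $\partial_1$, say, does not exist. The real and imaginary parts of the equations \eqref{reseq} are given by elements of $\Omega_{\bar L_\RR/\bar C_\RR}$. So $d\bar w_1$ is a linear combination of finitely many of these and of $d\bar w_2,\dots,d\bar w_k$.

Let $a\in\OO^N$ consist of $w$, followed by the real and imaginary parts of $z$, of the functions $f$ that occur, and of the $\zeta_j$ and $u_j$. Write $X_1,\dots,X_N$ for the corresponding real variables, and $X_z,X_f,X_{\zeta_j},X_{u_j}$ for the complex variables formed from them. In characteristic zero, the linear relations among the $d\bar a_i$ are generated by the differentials of the polynomial relations of $\bar a$ over $\bar C_\RR$. Lifting, we obtain a congruence of covectors
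\begin{equation}\label{covector}
dX_1\equiv\sum_{i=2}^k\alpha_i\,dX_i+\sum_l\beta_l\sigma_l\pmod\mm,\qquad\alpha_i,\beta_l\in\OO.
\end{equation}
Each $\sigma_l$ is either $dP(a)$, with $P\in(C_\RR\cap\OO)[X_1,\dots,X_N]$ and $P(a)\in\mm$, or the real or imaginary part of
$$dX_f-f'(z)\,dX_z\qquad\text{or}\qquad dX_{\zeta_j}-\zeta_j\,dX_{u_j}.$$
Choose $A_0$ so that $B=e^{\ell^{A_0}}$ bounds $a$ and the $\beta_l$. Fix $A>A_0$, and put $\delta=e^{-2\ell^A}$.

There are real polynomials $P_l$ of degree $\ell^{O_A(1)}$, depending on $\iota$ but with only $H^{o(1)}$ possibilities on each cell, such that almost everywhere
$$|P_l(a)|\ll\delta,\qquad|dP_l(a)-\sigma_l|\ll\delta.$$
For the first kind of $\sigma_l$, take $P$ itself. For the second, take the real or imaginary part of $X_f-\Phi(X_z)$, where $\Phi$ is a Taylor polynomial of $f$ at the centre of a disc containing $z(\iota)$ in a Whitney covering for its zeros and poles in $\Delta_4$. The degree bound holds because $|f|\le e^{\ell^{O(1)}}$ on the doubled disc. For the third kind, use a Taylor polynomial of the exponential at $0$ and the bound $|u_j|\le\ell^{O(1)}$.

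Apply Lemma~\ref{sard} to each possible map $(P_l)$, with a constant multiple of $\delta$ as the error and with $\rho=\delta^{1/2}$. On each cell, the union of the resulting hypersurfaces has degree $H^{o(1)}$. Suppose that $w$ is almost everywhere farther than $\rho$ from this union. Then we obtain a vector $\tau$ beginning with $(1,0,\dots,0)\in\RR^k$, such that
$$|\tau|\le\ell^{O_A(1)}B\delta^{-1/2},\qquad|\sigma_l(\tau)|\le\ell^{O_A(1)}B\delta^{1/2}.$$
In particular $\tau\in\OO^N$. Evaluating \eqref{covector} on $\tau$ shows that $1$ is congruent modulo $\mm$ to an element of absolute value at most $\ell^{O_A(1)}B^2e^{-\ell^A}$. This is impossible, since $A>A_0$.

Thus $w$ is almost everywhere within $e^{-\ell^A}$ of the union. As $A>A_0$ was arbitrary, $w$ is thin. We have used only that the partition has level $0$.
\end{proof}

\begin{corollary}\label{rescor}
\begin{enumerate}
\item The common kernel of $\bar\DD$ is $\bar C$. The same holds for every refinement of $\cP$ of level $0$.
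\item Let $w$ be a transcendence basis of $C(\bv)$ over $C$, chosen among the $v_j$. Then $\bar w$ is free for $\bar\DD$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $w\in\OO\cap L_\RR$ be thin. For each $A$ we have a set of $H^{o(1)}$ real numbers on each cell. If $A(\nu)\to\infty$ slowly enough, the union of these sets over $A\le A(\nu)$ still has $H^{o(1)}$ elements. A point of this union nearest to $w$ defines an element of $C$ congruent to $w$ modulo $\mm$. Hence, if $\bar a\notin\bar C$, the real or the imaginary part of $a$ is not thin. The derivation supplied by Proposition~\ref{residue} commutes with conjugation, so it does not kill $\bar a$.

(b) Suppose that $w$ is nonempty and thin, and let $\eta>0$. Since $e^{-\ell^2}$ is smaller than every fixed power of $1/H$, Lemma~\ref{det} places $w(\iota)$ almost everywhere on one of $H^{\eta+o(1)}$ hypersurfaces of bounded degree attached to its cell. Refine $\cP$ according to this hypersurface, putting the remaining points of each cell in one further part. For small $\eta$, the refinement has level $1/c$. The tuple $w$ is algebraically dependent over its field of constants, which contradicts the choice of $\cP$. So $w$ is not thin, and Proposition~\ref{residue} applies.
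\end{proof}

\subsection{Lifting derivations}
In $\Omega_{L/C}$, put
$$\theta_f=df-(\nabla f)\,dz\quad(f\in K^\sharp),\qquad\omega_j=\frac{d\xi_j}{\xi_j}-dy_j\quad(1\le j\le n).$$
For $j\le p$ we have $\omega_j=d\zeta_j/\zeta_j-du_j$. Let $\DD$ be the space of derivations of $L$ over $C$ on which all the $\omega_j$ and all the $\theta_f$ with $f\in K$ vanish.

\begin{proposition}\label{lift}
Let $w_1,\dots,w_k\in\OO$. If their residues are free for $\bar\DD$, then $w_1,\dots,w_k$ are free for $\DD$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{hahn} to $C_\RR\subset L_\RR$ and adjoin $\ii$. We may then regard $L$ as a subfield of $\HH=\bar L((t^\Gamma))$, with $C\subset\bar C((t^{\Gamma_0}))$. For a derivation $\partial_0$ of $\bar L$ over $\bar C$ and an additive map $\chi:\Gamma/\Gamma_0\to\bar L$, define a derivation of $\HH$ by
$$[\partial_0,\chi]\Big(\sum a_\gamma t^\gamma\Big)=\sum\big(\partial_0a_\gamma+\chi(\gamma)a_\gamma\big)t^\gamma.$$
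It preserves the valuation ring $\OO_\HH$ and induces $\partial_0$ on the residue field. Let $\mathcal E$ be the $\OO_\HH$-module generated by these derivations. Every $\partial\in\mathcal E$ kills $C$, and termwise differentiation gives
\begin{equation}\label{dlog}
\partial\log a=\partial a/a\qquad(a\in1+\mm),
\end{equation}
where $\log$ is the principal branch. The forms $\theta_f$ and $\omega_j$ define linear maps $\mathcal E\to\OO_\HH$.

We must show that the $dw_i$ are linearly independent modulo the forms defining $\DD$. A dependence would involve only a finite set $\mathcal F\subset K$ of functions. It therefore suffices to prove:
\begin{equation}\label{claim}
\parbox{0.8\textwidth}{every $\partial_0\in\bar\DD$ is induced by some $\partial\in\mathcal E$ on which $\omega_1,\dots,\omega_n$ and the $\theta_f$, $f\in\mathcal F$, vanish.}
\end{equation}
Indeed, lifts of derivations dual to the $\bar w_j$ give an invertible matrix $(\partial_iw_j)$. To prove \eqref{claim}, we replace the equations by a system whose reduction has full rank.

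By Corollary~\ref{rescor}(a), Lemma~\ref{ax} applies to $\overline{K^\sharp}\subset\bar L$, to $\bar\DD$, and to the forms $\bar\omega_j=d\bar\zeta_j/\bar\zeta_j-d\bar u_j$, $j\le p$. Choose $J\subset\{1,\dots,p\}$ indexing a basis of their span in $\Omega_{\bar L/\overline{K^\sharp}}$. Fix $j\le p$ outside $J$. The relation expressing $\bar\omega_j$ in this basis has coefficients in $\bar C$. Lift it to $\mathbf c\in\kappa^p$, supported on $J\cup\{j\}$, with $c_j=1$. The lemma gives $\mathbf c=\sum\gamma_l\bm_l$ with $\gamma_l\in\kappa$, and elements $a_l,b\in K^\sharp$, such that
$$\zeta^{\bm_l}\equiv a_l,\qquad\mathbf c\cdot u\equiv b\pmod\mm.$$
Since $\bar z\notin\bar C$, some element of $\bar\DD$ sends $\bar z$ to $1$. Applying it to these congruences gives $\nabla b\equiv\sum\gamma_l\nabla a_l/a_l$. This is an equality, because the residue map is injective on $K^\sharp$.

Now $\lambda_l=\bm_l\cdot u-\log(\zeta^{\bm_l}/a_l)$ is a logarithm of $a_l$ with bounded imaginary part. By Lemma~\ref{constants}, $b-\sum\gamma_l\lambda_l\in C$. Differentiating and using \eqref{dlog}, we obtain the exact identity
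\begin{equation}\label{exact}
\sum_ic_i\omega_i(\partial)=\sum_l\frac{\gamma_l}{a_l}\theta_{a_l}(\partial)-\theta_b(\partial)\qquad(\partial\in\mathcal E).
\end{equation}

Do this for every $j\le p$ outside $J$. Let $K_1\subset K^\sharp$ be generated over $\kappa(z)$ by $\mathcal F$ and all the resulting $a_l,b$. Let $f_1,\dots,f_d$ be a transcendence basis of $K_1$ over $\kappa(z)$, and put
$$\Theta=\{\theta_{f_1},\dots,\theta_{f_d}\}\cup\{\omega_j:j\in J\text{ or }j>p\}.$$
Suppose that $\Theta$ vanishes on $\partial\in\mathcal E$. Then $\partial=(\partial z)\nabla$ on $\kappa(z,f_1,\dots,f_d)$, and hence on $K_1$. By \eqref{exact}, the remaining $\omega_j$ vanish on $\partial$ too. So $\partial$ satisfies all the equations in \eqref{claim}.

The residues of $\sigma([\partial_0,\chi])$, $\sigma\in\Theta$, are linearly independent functionals on the space of all pairs $(\partial_0,\chi)$. Those coming from the $\theta_{f_i}$ and from $j\in J$ do not involve $\chi$, and they are independent by the choice of the $f_i$ and of $J$. For $j>p$, the functional is $\chi(\val\xi_j)$ plus a term involving only $\partial_0$, and the values $\chi(\val\xi_j)$ can be prescribed at will. Inverting a matrix over $\OO_\HH$, we find derivations $\partial_\sigma\in\mathcal E$ dual to $\Theta$.

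Finally, let $\partial_0\in\bar\DD$. It agrees with $(\partial_0\bar z)\nabla$ on $\overline{K^\sharp}$, so we can choose $\chi$ such that every $\sigma([\partial_0,\chi])$, $\sigma\in\Theta$, has residue zero. Then
$$\partial=[\partial_0,\chi]-\sum_{\sigma\in\Theta}\sigma([\partial_0,\chi])\,\partial_\sigma$$
induces $\partial_0$, and $\Theta$ vanishes on it. This proves \eqref{claim}.
\end{proof}

\subsection{End of the proof}
Since $\bar z\notin\bar C$, Corollary~\ref{rescor}(a) and Proposition~\ref{lift} give $\partial_1\in\DD$ with $\partial_1z=1$. Let $C^\dagger\supset C$ be the common kernel of $\DD$. Taking Wronskians with respect to $\partial_1$ shows that $K$ and $C^\dagger$ are linearly disjoint over $\CC$. Let $K^\dagger$ be the algebraic closure of $KC^\dagger$ in $L$, with its derivation $\nabla$. Every $\partial\in\DD$ equals $(\partial z)\nabla$ on $K^\dagger$. Put
$$\Lambda=\{\bm\in\ZZ^n:\xi^{\bm}\in K^\dagger\},\qquad\beta(\bm)=\bm\cdot\bh'-\frac{\nabla\xi^{\bm}}{\xi^{\bm}}\quad(\bm\in\Lambda).$$
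From $2\pi\ii\bv=\bh-y$ we get
\begin{equation}\label{dv}
2\pi\ii\,\partial(\bm\cdot\bv)=\beta(\bm)\,\partial z\qquad(\bm\in\Lambda,\ \partial\in\DD).
\end{equation}

\begin{lemma}\label{nondeg}
Let $\bm_1,\dots,\bm_k\in\Lambda$ be linearly independent, and let $\mu_1,\dots,\mu_k\in C$ be integer-valued and not all zero. Then $\sum\mu_j\beta(\bm_j)\ne0$.
\end{lemma}

\begin{proof}
Suppose that the sum vanishes. Take a ring \eqref{ring} with $\mu_j\in R_0\subset C^\dagger$ and $\xi^{\pm\bm_j}\in R$. Specialize at an index $\iota$ for which $\bm=\sum\mu_j(\iota)\bm_j$ is a nonzero integer vector. The product of the images of the $\xi^{\bm_j}$, raised to the powers $\mu_j(\iota)$, is a nonzero element $a$, algebraic over $K$, with $a'/a=\bm\cdot\bh'$. If $d=[K(a):K]$, the norm of $a$ has logarithmic derivative $d\,\bm\cdot\bh'$. Hence $\bg^{d\bm}\in K$, contrary to the hypothesis of Theorem~\ref{key}.
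\end{proof}

\begin{lemma}\label{rank}
The lattice $\Lambda$ has rank at least $c$. The elements $\bm\cdot\bv$, $\bm\in\Lambda$, generate a field of transcendence degree one over $C$.
\end{lemma}

\begin{proof}
Let $V\subset\Omega_{L/C}$ be the span of the $dv_j$. By Corollary~\ref{rescor}(b) and Proposition~\ref{lift}, no nonzero element of $V$ vanishes on $\DD$. So the subspace $V_0\subset V$ of forms vanishing on the hyperplane $\DD_0=\{\partial\in\DD:\partial z=0\}$ has dimension at most one.

The point $\xi$ is a common zero of the $F_j$, so $\trdeg_{K^\dagger}K^\dagger(\xi)\le n-c$. Hence
$$W=\Big\{\mathbf a\in L^n:\sum a_j\,d\xi_j/\xi_j=0\text{ in }\Omega_{L/K^\dagger}\Big\}$$
has dimension at least $c$. It contains $\Lambda$. A derivation in $\DD_0$ kills $K^\dagger$ and satisfies $\partial\xi_j/\xi_j=-2\pi\ii\,\partial v_j$. Therefore $\psi(\mathbf a)=\sum a_j\,dv_j$ defines a linear map $\psi:W\to V_0$.

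In $\Omega_{L/K^\dagger}$ we have $\omega_j=d\xi_j/\xi_j+2\pi\ii\,dv_j$. Every $\mathbf a\in\ker\psi$ thus satisfies $\sum a_j\omega_j=0$ there, and Lemma~\ref{ax} gives $\ker\psi\subset\Lambda\otimes L$. As $c\ge2$, it follows that $\Lambda\ne0$. For nonzero $\bm\in\Lambda$, \eqref{dv} and Lemma~\ref{nondeg} give $\psi(\bm)\ne0$. Hence
$$W=\ker\psi+L\bm\subset\Lambda\otimes L,$$
which proves the first assertion. The second holds because the $d(\bm\cdot\bv)$ span the line $V_0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{key}]
Choose linearly independent $\bm_1,\dots,\bm_c\in\Lambda$, and put $w_j=\bm_j\cdot\bv$. By Lemma~\ref{rank} and its proof, $w_1\notin C$ and the locus $Z$ of $w=(w_1,\dots,w_c)$ over $C$ is an irreducible curve. It is defined over $C_\RR$, since $w$ is real.

The curve $Z$ lies in no affine hyperplane. Indeed, the integer points of any complex affine hyperplane satisfy a nontrivial affine equation with integer coefficients. Choosing one such equation for each hyperplane, we would obtain $\sum\mu_jw_j=\mu_0$ with integer-valued $\mu_j\in C$ and $(\mu_1,\dots,\mu_c)\ne0$. Applying $\partial_1$ would contradict \eqref{dv} and Lemma~\ref{nondeg}. It follows that $\deg Z\ge c$.

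At almost every $\iota$, the equations of $Z$ define an absolutely irreducible real curve of the same degree passing through $w(\iota)$. Only $H^{o(1)}$ such curves occur on each cell, and $|w|\le H^{1+o(1)}$. By Theorem~\ref{pila}, after restriction to a member of the ultrafilter, $w$ takes at most $H^{1/c+o(1)}$ values on each cell. Refine $\cP$ according to these values. Since $\cP$ has level $1/c$, the refinement $\cP^+$ has level $0$, and $w_1\in C(\cP^+)$.

Lemma~\ref{generic} and Corollary~\ref{rescor}(a), applied to $\cP^+$, give a derivation in $\bar\DD(\cP^+)\subset\bar\DD$ that kills $\bar w_1$ but not $\bar z$. On the other hand $\bar w_1\notin\bar C$, since otherwise $w_1$ would be the integer nearest to an element of $C$, and so would belong to $C$. Thus some derivation in $\bar\DD$ does not kill $\bar w_1$. Consequently $\bar z,\bar w_1$ are free for $\bar\DD$. By Proposition~\ref{lift}, $z,w_1$ are free for $\DD$. This contradicts \eqref{dv}.
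\end{proof}

\section{Proof of the Main Theorems}\label{sMain}

The proximity terms are handled by the classical Wronskian argument.

\begin{lemma}\label{prox}
Let $f=\sum_{j=1}^kb_j\bg^{\bm_j}$, where $b_j\in K^\circ_{\bg}$ and the summands are linearly independent over $\CC$. Then for every $\epsilon>0$,
$$\int_0^{2\pi}\log^+\frac{\max_j|\bg^{\bm_j}(re^{\ii\theta})|}{|f(re^{\ii\theta})|}\,\frac{d\theta}{2\pi}\exc T(r)^\epsilon.$$
In particular, $m_f(0,r)\exc T(r)^\epsilon$ if some $\bm_j$ is zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{monomials}(b), each $\bg^{\bm_j}/f$ is a linear combination of the $f^{(i)}/f$ with very small coefficients. Apply the logarithmic derivative lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lattice $\{\bm:\bg^{\bm}\in K^\circ_{\bg}\}$ is saturated in $\ZZ^n$. An automorphism of the torus changes $T$ by a bounded factor, so we may assume that this lattice is $0\times\ZZ^{n-k}$. Put $\bg_0=(g_1,\dots,g_k)$. Then $k\ge1$ and $T_{\bg_0}\le T_{\bg}\exc2T_{\bg_0}$. Hence $K^\circ_{\bg_0}=K^\circ_{\bg}$, and $\bg_0$ satisfies the hypothesis of Theorem~\ref{key}.

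Substitute $g_{k+1},\dots,g_n$ for the last variables in generators of the ideal of $Y$. These functions are algebraically independent, so the resulting polynomials define a base change of the generic fibre of $Y\to(\CC^*)^{n-k}$. That fibre is empty or has codimension at least $c$. Theorem~\ref{key} now gives (a).

For (b), each maximal cone of the fan gives a chart $\CC^n\subset X$, centred at a fixed point, whose coordinates form a basis of the characters of the torus. The closed unit polydiscs of these charts cover $X$. In each chart, the ideal of $\overline Y$ contains a polynomial $G$ with $G(0)\ne0$. On the polydisc, a Weil function of $\overline Y$ is at most $\log^+(1/|G|)+O(1)$. Summing over the charts and applying Lemma~\ref{prox}, we get
\begin{equation}\label{mY}
m_{\bg}(\overline Y,r)\exc T(r)^\epsilon.
\end{equation}
Adding this to (a) and adjusting $\epsilon$ proves (b).
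\end{proof}

\begin{proof}[Proof of Theorem~\ref{gcd} and Corollary~\ref{fg}]
Part (a) is Theorem~\ref{main}(a) for $Y=\{F=G=0\}$ and $c=2$. Part (b) follows from (a), \eqref{Tgcd} and Lemma~\ref{prox}. For the corollary, apply (a) if $(f,g)$ has Zariski dense image. Otherwise some nontrivial monomial in $f$ and $g$ is a constant other than $1$, and then $f-1$ and $g-1$ have no common zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smt}]
We reduce multiple zeros to common zeros by differentiation, as in \cite{CZ,GSW}. Use the coordinates from the proof of Theorem~\ref{main}. Substitute $g_{k+1},\dots,g_n$ in a squarefree equation of $D\cap(\CC^*)^n$. Localization and extension of a field of characteristic zero preserve reducedness, so we obtain a squarefree $F\in K^\circ_{\bg}[x_1^{\pm1},\dots,x_k^{\pm1}]$. Let $\nabla_{\bg}$ be the derivation of this ring that differentiates coefficients and sends $x_j$ to $h_j'x_j$. Then $F(\bg_0)'=(\nabla_{\bg}F)(\bg_0)$, and so
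$$N_{\bg}(D,r)-N^{(1)}_{\bg}(D,r)=N_{\gcd}\big(F(\bg_0),(\nabla_{\bg}F)(\bg_0),r\big)+O(1).$$

Suppose that an irreducible factor $P$ of $F$ divides $\nabla_{\bg}F$. Then $P$ divides $\nabla_{\bg}P$, and comparison of Newton polytopes gives $\nabla_{\bg}P=\lambda P$ with $\lambda\in K^\circ_{\bg}$. Every term of $P(\bg_0)$ therefore has logarithmic derivative $\lambda$. Since $P$ has at least two terms, some nontrivial monomial in $\bg_0$ is very small, which is false. Thus $F$ and $\nabla_{\bg}F$ are coprime, and Theorem~\ref{key} with $c=2$ proves (a).

The proof of \eqref{mY} does not use the codimension, so it applies to $D$. This gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quot}]
Suppose that $\bg$ has Zariski dense image. Lemma~\ref{prox} and Jensen's formula give $T_{\mathfrak g_G}(r)\exc N_{G(\bg)}(0,r)+T(r)^{1/2}$. Since $F(\bg)/G(\bg)$ is entire, $N_{G(\bg)}(0,r)=N_{\gcd}(F(\bg),G(\bg),r)$. Theorem~\ref{gcd} then yields $T_{\mathfrak g_G}(r)\exc2T(r)^{1/2+\epsilon/2}$, contrary to the hypothesis.
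\end{proof}

\section{GCD with Moving Targets}\label{sMoving}

In \cite[Th.~5.1]{LW}, the coefficients of $F$ and $G$ may be any functions of characteristic $o(T_{\bg}(r))$. No fixed power saving is possible in that generality, since $F$ and $G$ can be multiplied by a common small function with many zeros. For very small coefficients, the square root bound persists.

\begin{theorem}
Let $\bg:\CC\to(\CC^*)^n$ be a nonconstant holomorphic map with $\bg^{\bm}\notin K^\circ_{\bg}$ for all $\bm\ne0$. Let $F,G\in K^\circ_{\bg}[x_1,\dots,x_n]$ be nonconstant and coprime, and let $\epsilon>0$.
\begin{enumerate}
\item We have $N_{\gcd}(F(\bg),G(\bg),r)\exc T_{\bg}(r)^{1/2+\epsilon}$.
\item If $F$ or $G$ has a nonzero constant term, the same bound holds for $T_{\gcd}(F(\bg),G(\bg),r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is Theorem~\ref{key} with $c=2$. By Lemma~\ref{monomials}(a), Lemma~\ref{prox} applies to $F(\bg)$ and to $G(\bg)$. Part (b) therefore follows from (a) and \eqref{Tgcd}.
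\end{proof}

\end{document}
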